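\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathcal C}
\newcommand{\nest}{\sqsubseteq}
\newcommand{\propnest}{\sqsubset}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Lk}{Lk}
\newenvironment{proofofclaim}{\begin{proof}[Proof of the claim]\renewcommand{\qedsymbol}{$\blacksquare$}}{\end{proof}}

\title[Flat closing without equivariance]{Flat closing for groups quasi-isometric to hierarchically hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

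\begin{document}

\begin{abstract}
We prove that a finitely generated group quasi-isometric to a hierarchically hyperbolic space (HHS) contains an undistorted free abelian subgroup whose rank is the largest dimension of a quasiflat. No compatibility between the group and the hierarchy is assumed. In particular, such a group is hyperbolic if and only if it has no $\Z^2$ subgroup. It follows that if a right-angled Artin group, a Coxeter group or any hierarchically hyperbolic group contains $\Z^n$, then so does every group quasi-isometric to it. It also follows that flat closing holds, in every dimension, for CAT(0) spaces that are HHSs, and that Martelli's counterexample to flat closing is not quasi-isometric to any HHS.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Free abelian subgroups of non-positively curved groups can be seen in the geometry: if $G$ acts geometrically on a CAT(0) space, then every $\Z^n\leq G$ acts cocompactly on an $n$--dimensional flat \cite{BH}. The flat closing problem asks for the converse. Bangert and Schroeder proved it for closed real analytic manifolds of non-positive curvature \cite{BS}, and Caprace and Zadnik found $\Z^n$ subgroups in cocompact lattices of products of $n$ geodesically complete spaces \cite{CZ}. In general the converse fails, since Martelli has constructed a CAT(0) group that is not hyperbolic and contains no $\Z^2$ \cite{Mar}. One would therefore like to know which large-scale geometries force flats to close up.

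Hierarchically hyperbolic spaces (HHSs) \cite{BHS17,BHS19} are a natural candidate. They include mapping class groups and compact special groups, and their top-dimensional quasiflats are well understood \cite{BHS21}. Azuelos and Hagen recently proved that a hierarchically hyperbolic \emph{group} (HHG) of rank $\nu$ contains $\Z^\nu$ \cite{AH}. Their hypothesis, however, is not a geometric one. An HHG must act on its hierarchy, with finitely many orbits of domains, and their proof uses this action to find product regions with cocompact stabilisers. Being an HHS is invariant under quasi-isometry, but being an HHG is not. The $(3,3,3)$ triangle group is not an HHG \cite{PS}. The groups of Leary and Minasyan \cite{LM} are quasi-isometric to the product of a plane and a tree, yet they are not even virtually HHGs, by the theorem on commensurators in \cite{AH}.

We show that the geometry alone suffices.

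\begin{thm}[Quasiflat closing]\label{thm:main}
Let $G$ be a finitely generated group that is quasi-isometric to a hierarchically hyperbolic space. Let $\nu$ be the largest $n$ for which $\R^n$ embeds quasi-isometrically in $G$. Then $G$ has an undistorted subgroup isomorphic to $\Z^\nu$.
\end{thm}

The first consequence is an algebraic test for hyperbolicity.

\begin{cor}\label{cor:hyp}
A finitely generated group quasi-isometric to an HHS is hyperbolic if and only if it has no $\Z^2$ subgroup.
\end{cor}

Since the hypothesis of Theorem~\ref{thm:main} is geometric, the theorem transports abelian subgroups across quasi-isometries.

\begin{cor}\label{cor:qi}
Let $\Gamma$ be virtually an HHG. If $\Gamma$ contains $\Z^n$, then every finitely generated group quasi-isometric to $\Gamma$ contains an undistorted $\Z^n$.
\end{cor}

This applies to right-angled Artin groups and all virtually compact special groups \cite{BHS17}, to Artin groups of extra-large type \cite{HMS}, and, by recent work of Cashen, Chu and Tao, to all finitely generated Coxeter groups \cite{CCT}. For mapping class groups the conclusion already follows from quasi-isometric rigidity \cite{BKMM}. For right-angled Artin groups with finite outer automorphism group, Huang and Kleiner have a structure theory for the groups in the quasi-isometry class \cite{HK}. We know of no earlier proof for arbitrary right-angled Artin or Coxeter groups.

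In the original setting of the problem we obtain:

\begin{cor}\label{cor:cat0}
Let $G$ act geometrically on a proper CAT(0) space $X$ that is quasi-isometric to an HHS. If $X$ contains an $n$--dimensional flat, then it contains one on which some $\Z^n\leq G$ acts cocompactly.
\end{cor}

The case of cube complexes with a factor system is in \cite{AH}. Read in the other direction, Corollary~\ref{cor:hyp} is an obstruction:

\begin{cor}\label{cor:martelli}
Martelli's group is not quasi-isometric to any HHS.
\end{cor}

\begin{remark}
We do not prove that \emph{every} abelian subgroup of $G$ is undistorted, as is the case in an HHG. Theorem~\ref{thm:main} identifies $\nu$ with the largest rank of an undistorted free abelian subgroup.
\end{remark}

\subsection{Sketch of the proof}
Fix an HHS structure on $G$. Elements of $G$ need not preserve its domains, product regions or orthants. They do preserve quasiflats and their coarse intersections. As in \cite[\S5]{BHS21}, these intersections can be computed in a simplicial complex whose vertices, the \emph{hinges}, are boundary points of domains. There may be uncountably many hinges, but there are only countably many unbounded domains, and so only countably many links of hinges. This countability replaces the cofinite action used in \cite{AH}.

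We regard quasiflats as points of a dynamical system, as one does with tilings, and pass to a minimal subsystem. Each quasiflat $F$ in it is a product of lines for \emph{some} HHS structure, obtained as a limit of translates of the given one. Comparing the two structures shows that a hinge of $F$ whose domain has infinite boundary must correspond to a half-space of $F$. For generic $F$, this lets us attach to $F$ an equivariant invariant with countably many values. By Baire's theorem the invariant is generically constant on an open set. The returns of $F$ to that set then give a subgroup $H$ that coarsely contains $F$ and preserves a subspace quasi-isometric to $\R^k\times Y_1\times\dots\times Y_r$, with $k+r=\nu$ and each $Y_i$ hyperbolic.

It remains to close a flat in this product, on which $H$ is not known to be cocompact. The Breuillard--Green--Tao theorem \cite{BGT} gives a commensurated $\Z^k$ along the Euclidean factor. Commensurated subgroups arise from quasi-actions on hyperbolic factors in a similar way in work of Margolis \cite{Mrg}. Elements of $H$ may rotate this $\Z^k$ irrationally, as in \cite{LM}, but we find one that does not and that is loxodromic on every $Y_i$. As in \cite{CZ,AH}, a centraliser associated with this regular element is the subgroup we want.

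\subsection{Outline of the paper}
Section~\ref{sec:background} contains background. The minimal system is constructed in Section~\ref{sec:recurrent}, and its generic members are studied in Section~\ref{sec:generic}. Section~\ref{sec:product} builds the invariant product, and Section~\ref{sec:closing} proves Theorem~\ref{thm:main}. The corollaries are deduced in Section~\ref{sec:applications}. Appendix~\ref{app:limits} checks that a limit of HHS structures is an HHS structure.

\section{Background on hierarchically hyperbolic spaces}\label{sec:background}

Throughout, $G$ is a finitely generated group with a word metric $d$, and $|g|=d(1,g)$. For $A,B\subseteq G$, we write $A\prec B$ if $A$ lies in a bounded neighbourhood of $B$, and $A\sim B$ if $A\prec B\prec A$.

\subsection{Structures and rank}
An \emph{HHS structure on $G$} is an HHS structure $\mathfrak S$ on the metric space $(G,d)$, in the sense of \cite[Defn.~1.1]{BHS19}. One exists if $G$ is quasi-isometric to an HHS \cite[Prop.~1.10]{BHS19}. We use the usual notation $\C U$, $\pi_U$, $d_U$, $\rho^U_V$, $\perp$, $\pitchfork$ and $\nest$, and we write $\propnest$ for proper nesting. The maps $\pi_U$ are assumed to be uniformly coarsely surjective. Besides the distance formula and the realisation theorem \cite[Thms.~4.5 and~3.1]{BHS19}, we need two facts.
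\begin{enumerate}[(H1)]
\item If $U$ and $V$ are nested or orthogonal, and the bounded sets $\rho^U_Z$ and $\rho^V_Z$ are both defined, then these sets are uniformly close \cite[Defn.~1.1]{BHS19}, \cite[Lem.~1.5]{DHS}.
\item An HHS is hyperbolic if $\min\{\diam\C U,\diam\C V\}$ is bounded over all pairs $U\perp V$ \cite[Cor.~2.15]{BHS21}.
\end{enumerate}
Any two points have large projections to only finitely many domains. Since $G$ is countable, only countably many domains are unbounded.

We say that a structure has \emph{rank $\nu$} if it has $\nu$ pairwise orthogonal unbounded domains, and there is a constant $C$ such that no $\nu+1$ pairwise orthogonal domains all have diameter greater than $C$. In \cite{BHS21} this is called asymphoric of rank $\nu$. In that case $\nu$ is the largest dimension of a quasi-isometrically embedded Euclidean space \cite[Thm.~1.15]{BHS21}. For the rest of this section, fix a structure of rank $\nu$ on $G$. A \emph{quasiflat} is a subset at finite Hausdorff distance from the image of a quasi-isometric embedding of $\R^\nu$.

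\subsection{Hinges and orthants}
A \emph{hinge} is a pair $v=(U_v,p)$, where the domain $U_v$ is one of $\nu$ pairwise orthogonal unbounded domains and $p\in\partial\C U_v$. It determines a hierarchy ray $\gamma_v$, unique up to $\sim$, whose projection to $\C U_v$ converges to $p$ \cite[\S5]{BHS21}. The projection of $\gamma_v$ to any other domain is bounded, and it is uniformly bounded for domains not nested in $U_v$.

Let $\mathcal K$ be the flag complex whose vertices are the hinges, two being adjacent when their domains are orthogonal. A simplex with $\nu$ vertices is a \emph{top simplex}. Each simplex $\sigma$ has a \emph{standard orthant} $O_\sigma\colon[0,\infty)^\sigma\to G$. Up to an error depending only on $\sigma$, the projection $\pi_VO_\sigma(t)$ equals $\pi_V\gamma_v(t_v)$ if $V\nest U_v$ for some $v\in\sigma$, and equals $\pi_V(1)$ otherwise.

For a finite subcomplex $L\subset\mathcal K$, let $\Cone(L)$ be the set of vectors in $[0,\infty)^{L^{(0)}}$ supported on a simplex of $L$, with the $\ell_1$ metric.

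\begin{lem}\label{lem:cone}
The map $\Cone(L)\to G$ given by $t\mapsto O_{\operatorname{supp}t}(t)$ is a quasi-isometric embedding.
\end{lem}

\begin{proof}
Constants may depend on $L$, but not on the domain $V$. Let $v\neq w$ be vertices of $L$. We claim that, unless $V=U_v=U_w$, one of $\pi_V\gamma_v$ and $\pi_V\gamma_w$ has uniformly bounded diameter.

Suppose both are large, so that $V\nest U_v$ and $V\nest U_w$. If $U_v=U_w$, then bounded geodesic image puts $\rho^V_{U_v}$ near the projections of both rays, and these diverge. If $U_v\neq U_w$, then after exchanging $v$ and $w$ we have $U_w\propnest U_v$ or $U_w\pitchfork U_v$, and $\rho^V_{U_v}$ is near $\rho^{U_w}_{U_v}$ by (H1). In either case $\rho^V_{U_v}$ lies in a bounded set independent of $V$. A fixed tail of $\pi_{U_v}\gamma_v$ stays far from this set, so bounded geodesic image bounds $\diam\pi_V\gamma_v$. This proves the claim.

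It follows that the $d_V$--distance between the images of $t$ and $t'$ agrees with $\sum_v d_V(\gamma_v(t_v),\gamma_v(t'_v))$ up to uniform additive and multiplicative error. When $V$ is the domain of several hinges, we use that their rays diverge in $\C V$ and that a simplex contains at most one of them. Now apply the distance formula.
\end{proof}

Let $|L|$ be the image of this map. The empty complex corresponds to a single point. Applying Lemma~\ref{lem:cone} to $L\cup L'$ shows that $|L|\prec|L'|$ if and only if $L\subseteq L'$. It also shows that $|L\cap L'|$ is the \emph{coarse intersection} of $|L|$ and $|L'|$, meaning that it is at finite Hausdorff distance from the intersection of their $s$--neighbourhoods for all large $s$.

A subset $A\subseteq G$ is \emph{polyhedral} if $A\sim|L|$ for some finite $L$. We then identify $A$ with $L$, and for polyhedral sets we write $\cap$ for coarse intersection. A polyhedral set has \emph{full dimension} if it contains a top simplex. Equivalently, its growth has degree $\nu$, so this notion does not depend on the structure.

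\begin{thm}[{\cite[Thm.~A]{BHS21}}]\label{thm:BHS}
In an HHS of rank $\nu$, every quasi-isometrically embedded $\R^\nu$ is at finite Hausdorff distance from a finite union of standard orthants.
\end{thm}

Thus quasiflats are polyhedral. Call a subset \emph{canonical} if it is the coarse intersection of finitely many quasiflats. Canonical sets are permuted by $G$, and they are polyhedral for \emph{every} structure of rank $\nu$.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item If a polyhedral set is quasi-isometric to $\R^a\times[0,\infty)^b$, then each of its maximal simplices has $a+b$ vertices.
\item In a quasiflat, each codimension-one face of a top simplex lies in a second top simplex.
\item If two hinges have the same domain, then transposing them is an automorphism of $\mathcal K$ that takes quasiflats to quasiflats.
\end{enumerate}
\end{lem}

\begin{proof}
A maximal simplex with $m$ vertices gives arbitrarily large balls in the cone that are isometric to balls in $\R^m$. Comparing growth proves (1). If (2) failed, the cone would contain arbitrarily large balls isometric to balls centred on the boundary of a half-space of $\R^\nu$. In the limit we would obtain a quasi-isometric embedding of $\R^\nu$ into a half-space. This is impossible, since quasi-isometric embeddings $\R^\nu\to\R^\nu$ are coarsely surjective. For (3), adjacency depends only on domains, and isomorphic complexes have isometric cones.
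\end{proof}

A hinge is \emph{rich} if its domain has infinite boundary. Only countably many hinges are not rich. If $v$ is a rich hinge of a quasiflat $F$, we may \emph{flip} $v$, by transposing it with a hinge $v'\notin F$ that has the same domain. The result is a quasiflat $F'$ such that $F\cap F'$ consists of the simplices of $F$ that omit $v$.

We also need the standard Morse property of top-dimensional quasiflats.

\begin{lem}\label{lem:morse}
For each $\lambda$ there is $D$ such that, if the images of two $(\lambda,\lambda)$--quasi-isometric embeddings $\R^\nu\to G$ are at finite Hausdorff distance, then that distance is at most $D$.
\end{lem}

\begin{proof}
Otherwise, rescale a sequence of counterexamples by their Hausdorff distances. We obtain an asymptotic cone $\mathbf X$ with bilipschitz flats $\mathbf F,\mathbf F'$ at finite Hausdorff distance and a point $x\in\mathbf F-\mathbf F'$. The cone is bilipschitz to a complete CAT(0) space whose compact subsets have dimension at most $\nu$ \cite[\S1]{BHS21}, \cite{Bow}. Hence $H_\nu(\mathbf F,\mathbf F-x)\to H_\nu(\mathbf X,\mathbf X-x)$ is injective \cite[Thm.~A]{Kle}, \cite[\S6.1]{KL}.

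A round sphere about $x$ in $\mathbf F$ maps continuously to $\mathbf F'$, with displacement bounded independently of its radius. If the radius is large, the geodesic homotopy misses $x$. Since $\mathbf F'$ is contractible and misses $x$, the sphere is null-homotopic in $\mathbf X-x$. As $\mathbf X$ is contractible, this contradicts injectivity.
\end{proof}

\subsection{Products}
The following is a version of the standard product regions of \cite[\S5]{BHS19} for sets of domains.

\begin{lem}\label{lem:products}
Let $\mathfrak D_0,\dots,\mathfrak D_m$, with $m\geq1$, be nonempty sets of domains, such that members of different sets are orthogonal. Then there are sets $\mathfrak S_i\supseteq\mathfrak D_i$ with the same property, hierarchically quasiconvex subsets $X_i\subseteq G$, and a quasi-isometric embedding $\Theta\colon\prod_iX_i\to G$, such that the following hold with errors independent of $V$.
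\begin{enumerate}
\item The set $\pi_V(X_i)$ is coarsely $\C V$ if $V\in\mathfrak S_i$, and is coarsely $\pi_V(1)$ otherwise.
\item The projection $\pi_V\Theta(x_0,\dots,x_m)$ is coarsely $\pi_V(x_i)$ if $V\in\mathfrak S_i$, and is coarsely $\pi_V(1)$ if $V$ lies in no $\mathfrak S_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Enlarge the $\mathfrak D_i$ to a maximal mutually orthogonal family $(\mathfrak S_i)$. Each $\mathfrak S_i$ is closed under passing to nested domains. Let $Z$ lie in no $\mathfrak S_i$. By maximality, at least two of the $\mathfrak S_i$ contain a domain that is not orthogonal to $Z$. By (H1), the sets $\rho^V_Z$, for $V\in\bigcup_i\mathfrak S_i$ not orthogonal to $Z$, therefore all lie uniformly close to one point $\rho_Z$.

Given $x_0,\dots,x_m\in G$, put $b_V=\pi_V(x_i)$ for $V\in\mathfrak S_i$, and $b_Z=\rho_Z$ for the other domains $Z$. This tuple is uniformly consistent. The only case needing comment is that of non-orthogonal $Z,Z'$ outside $\bigcup_i\mathfrak S_i$, with $Z\pitchfork Z'$ or $Z\propnest Z'$. Choose $V\in\bigcup_i\mathfrak S_i$ not orthogonal to $Z$. If $V$ is not orthogonal to $Z'$, then partial realisation gives a point projecting near both $\rho_Z$ and $\rho_{Z'}$. If $V\perp Z'$, then $Z\pitchfork Z'$, and $\rho^{Z'}_Z$ is near $\rho_Z$ by (H1).

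Let $\Theta(x_0,\dots,x_m)$ realise the tuple. Let $X_i$ be the image of $\Theta$ when all arguments but the $i$th equal $1$. The conclusions follow from the distance formula.
\end{proof}

In particular, $\gamma_v\prec X_i$ whenever $U_v\in\mathfrak S_i$. Moreover, if $L_i$ is a finite complex with domains in $\mathfrak S_i$ for each $i$, then $\Theta$ coarsely identifies $\prod_i|L_i|$ with the join $|L_0*\dots*L_m|$.

\section{Recurrent quasiflats}\label{sec:recurrent}

From now on $G$ is infinite and has an HHS structure $\mathfrak S_0$. In this section we construct a minimal system of quasiflats and locate their rich hinges.

\subsection{A minimal system}

\begin{defn}
A map $f\colon\Z^\nu\to G$ is \emph{straight} for an HHS structure if there are pairwise orthogonal domains $U_1,\dots,U_\nu$ and a constant $C$ such that, for all $x,y\in\Z^\nu$,
\[
\bigl|\,d_{U_i}(f(x),f(y))-|x_i-y_i|\,\bigr|\leq C\quad\text{for all }i,
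\]
and $d_V(f(x),f(y))\leq C$ for all other domains $V$.
\end{defn}

\begin{prop}\label{prop:omega}
There are $\nu\geq1$ and a nonempty set $\Omega$ of uniform quasi-isometric embeddings $\Z^\nu\to G$ with the following properties.
\begin{enumerate}
\item $\Omega$ is closed under pointwise limits, left multiplication by $G$, and the shifts $f\mapsto f(n+\cdot\,)$. No nonempty proper subset of $\Omega$ has these properties.
\item Each $f\in\Omega$ is straight for some HHS structure of rank $\nu$ on $G$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\nu$ be the largest integer for which there is a sequence of pairwise orthogonal tuples $(U^n_1,\dots,U^n_\nu)$ in $\mathfrak S_0$ with $\min_i\diam\C U^n_i\to\infty$. The \emph{level} of a domain is the length of the longest chain of domains below it. Choose the sequence so that the sum of the levels is constant and as small as possible. After discarding finitely many terms, the domains properly nested in the $U^n_i$ have uniformly bounded diameter. Indeed, otherwise we could pass to a subsequence and lower a level. By the choice of $\nu$, the same holds for the domains orthogonal to all of $U^n_1,\dots,U^n_\nu$.

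Choose longer and longer geodesics in the spaces $\C U^n_i$. Partial realisation gives maps $f_n$ from larger and larger boxes in $\Z^\nu$ to $G$ that satisfy the conditions for straightness with a uniform $C$. By the distance formula, they are uniform quasi-isometric embeddings.

Let $\Omega'$ be the set of maps $\Z^\nu\to G$ whose restriction to each finite box is, up to left multiplication and shifting, a restriction of some $f_n$. Since $G$ is locally finite, $\{f\in\Omega':f(0)=1\}$ is nonempty and compact. So $\Omega'$ has a minimal subset $\Omega$ as in (1).

Let $f\in\Omega$. On $[-m,m]^\nu$, the map $f$ satisfies the conditions for straightness, with the same $C$, for some translate $g_m\mathfrak S_0$. By Lemma~\ref{lem:limit}, $f$ is straight for an ultralimit of these translates. That structure has $\nu$ pairwise orthogonal unbounded domains, and it inherits the bound on $\nu+1$ pairwise orthogonal domains. So it has rank $\nu$.
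\end{proof}

In particular, $G$ has a structure of rank $\nu$, so $\nu$ is the integer in Theorem~\ref{thm:main}. If $\nu=1$, then $G$ is an infinite hyperbolic group by (H2), and the theorem holds. We assume from now on that $\nu\geq2$, and we \emph{fix one structure $\mathfrak S$ of rank $\nu$}. Hinges and simplices are those of $\mathfrak S$ unless we say otherwise.

Let $\Omega_0=\{f\in\Omega:f(0)=1\}$, so that $\Omega\cong G\times\Omega_0$ is a Baire space. The group $\Z^\nu$ acts minimally on the compact space $\Omega_0$ by $n\cdot f=f(n)^{-1}f(n+\cdot\,)$. Hence, for each $f\in\Omega_0$ and each nonempty open $O\subseteq\Omega_0$, the set $\{n:n\cdot f\in O\}$ is coarsely dense in $\Z^\nu$.

\subsection{Rich hinges correspond to half-spaces}
For $f\in\Omega$, write
\[
F=f(\Z^\nu),\qquad F_i^{\pm}=f(\{\pm x_i\geq0\}),\qquad W_i=f(\{x_i=0\}).
\]

\begin{prop}\label{prop:star}
Let $f\in\Omega$ and let $v$ be a rich hinge of $F$. Then there are an index $i$ and a sign $\epsilon$ such that $F_i^+$, $F_i^-$ and $W_i$ are canonical, $F_i^\epsilon=v*W_i$, and $F_i^{-\epsilon}$ consists of the simplices of $F$ that omit $v$.
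\end{prop}

\begin{proof}
Let $\mathfrak T$ be a structure of rank $\nu$ for which $f$ is straight, with domains $U_1,\dots,U_\nu$. In $\mathfrak T$, the quasiflat $F$ is the join $\{b_1^+,b_1^-\}*\dots*\{b_\nu^+,b_\nu^-\}$, where $b_i^\pm$ have domain $U_i$. Its top simplices are the images of the coordinate orthants.

Let $I$ be the set of $i$ for which $\mathfrak T$ has a hinge $a\neq b_i^\pm$ whose domain is orthogonal to $U_j$ for all $j\neq i$. For such a hinge $a$, the $\mathfrak T$--complexes $E_a^\pm=W_i*\{a,b_i^\pm\}$ are isomorphic to $F$, so they are quasiflats. Thus $F_i^\pm=F\cap E_a^\pm$, $W_i$ and $W_i*a=E_a^+\cap E_a^-$ are canonical. A \emph{chamber} is a set $\bigcap_{i\in I}F_i^{\epsilon_i}$, understood to be $F$ if $I=\emptyset$. Chambers are canonical and cover $F$.

\setcounter{claim}{0}
\begin{claim}\label{claim:chamber}
If a quasiflat meets a chamber in a set of full dimension, then it contains that chamber.
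\end{claim}

\begin{proofofclaim}
Work in $\mathfrak T$. The quasiflat contains a top simplex of the chamber. For $j\notin I$, the face of this simplex opposite $b_j^\pm$ lies in just one other top simplex of the hinge complex, namely the one obtained by changing that sign. Apply Lemma~\ref{lem:basic}(2) repeatedly.
\end{proofofclaim}

Flip $v$ to $v'$ in $\mathfrak S$, obtaining a quasiflat $F'$. By Lemma~\ref{lem:basic}(2), some top simplex of $F$ omits $v$. So $F\cap F'$ has full dimension, but it is not all of $F$. Therefore, in $\mathfrak T$, there are two adjacent top simplices of $F$ of which exactly one lies in $F'$. Let their common face $\tau_0$ lie in $W_i$. By Lemma~\ref{lem:basic}(2), $F'$ contains a top simplex $\tau_0*a$ of $\mathfrak T$ with $a\neq b_i^\pm$. So $i\in I$, and the canonical set $E_a^+\cap E_a^-$ meets $F'$ in a set of full dimension. It meets $F$ in $W_i$.

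From now on we work in $\mathfrak S$. The complex $E_a^+\cap E_a^-\cap F'$ contains a top simplex. This simplex is not in $F$, so it has the form $\tau*v'$. Let $\Delta$ be a chamber containing $\tau*v$, and let $\epsilon$ be its sign in the $i$th coordinate. Transposing $v$ and $v'$ takes $E_a^+$ and $E_a^-$ to quasiflats that contain $\tau*v$, and hence contain $\Delta$ by Claim~\ref{claim:chamber}. The transposition fixes every simplex of $\Delta$ that omits $v$. Consequently
\[
\text{every simplex of $\Delta$ that omits $v$ lies in } E_a^+\cap E_a^-\cap F=W_i.
\]
Thus $v\in\Delta$. For $j\in I-\{i\}$, the set $\Delta\cap W_j$ is not contained in $W_i$, so $v\in W_j$. It follows that $v$ lies in every chamber contained in $F_i^\epsilon$.

A chamber that contains $v$ is not contained in $F'$. By Claim~\ref{claim:chamber}, none of its top simplices lies in $F'$, so they all contain $v$. Hence every top simplex of $F_i^\epsilon$ contains $v$. If $v$ lay in $W_i$, it would lie in every chamber, and so in every top simplex of $F$, which is false. Therefore $v\notin W_i$, and so $v\notin F_i^{-\epsilon}$.

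Finally, let $\tau'*v$ be a top simplex of $F_i^\epsilon$. Then $\tau'$ lies in a second top simplex of $F$. That simplex omits $v$, so it lies in $F_i^{-\epsilon}$, and hence $\tau'\subseteq W_i$. All maximal simplices of $F_i^\epsilon$ are top simplices, by Lemma~\ref{lem:basic}(1). So $F_i^\epsilon=v*W_i$, and the last assertion follows.
\end{proof}

\section{Generic quasiflats}\label{sec:generic}

The purpose of this section is to produce a subgroup that coarsely contains a quasiflat and acts on its rich hinges in a controlled way.

\subsection{Tame and wild directions}
Let $e_1,\dots,e_\nu$ be the standard basis of $\Z^\nu$. The \emph{half-axis} $(i,\epsilon)$ of $f\in\Omega$ is $f(\epsilon\N e_i)$. In the situation of Proposition~\ref{prop:star}, we say that $v$ \emph{governs} this half-axis. At most one hinge governs a given half-axis.

On $\Cone(F)$, the $v$--coordinate is the distance to the cone on the simplices omitting $v$. So the $v$--coordinate tends to infinity along the half-axis that $v$ governs, and is bounded along the others. With Lemma~\ref{lem:cone}, this gives the following.
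\begin{enumerate}[(G1)]
\item A half-axis is governed by a hinge with domain $U$ if and only if $\partial\C U$ is infinite and $\pi_U$ is unbounded on the half-axis. The hinge is then the limit of the projected half-axis.
\item An ungoverned half-axis lies in a bounded neighbourhood of the subcomplex of $F$ spanned by the hinges that are not rich.
\item If $v$ governs a half-axis, and the half-axis lies in a bounded neighbourhood of a quasiflat $E$, then $v\in E$.
\end{enumerate}

For a countable family $\mathcal Q$ of quasiflats, let $\Omega(i,\epsilon,\mathcal Q)$ be the set of $f\in\Omega$ whose half-axis $(i,\epsilon)$ lies in a bounded neighbourhood of some member of $\mathcal Q$. Call $(i,\epsilon)$ \emph{tame} if $\Omega(i,\epsilon,\mathcal Q)=\Omega$ for some such $\mathcal Q$, and \emph{wild} otherwise.

\begin{lem}\label{lem:wild}
If $(i,\epsilon)$ is wild, then $\Omega(i,\epsilon,\mathcal Q)$ is meagre for every countable $\mathcal Q$, and the half-axis $(i,\epsilon)$ is governed for a comeagre set of $f\in\Omega$.
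\end{lem}

\begin{proof}
We may enlarge $\mathcal Q$ to be $G$--invariant. Then $\Omega(i,\epsilon,\mathcal Q)$ is a countable union of closed sets, and it is invariant under $G$ and under shifts. If it is not meagre, then it has interior, so it equals $\Omega$ by minimality. This proves the first assertion.

There are countably many finite complexes without rich hinges. For each one that lies in some quasiflat, put one such quasiflat in $\mathcal Q$. By (G2), the first assertion now implies the second.
\end{proof}

Permute the coordinates and change their signs so that $(i,+)$ is wild for $1\leq i\leq r$, while $(i,+)$ and $(i,-)$ are both tame for $i>r$. Put $k=\nu-r$. Either of $k$ and $r$ may be zero.

Let $\Omega^*$ be the set of $f\in\Omega$ such that, for every $g\in G$ and $i\leq r$, the half-axis $(i,+)$ of $gf$ is governed. This set is comeagre, and it is invariant under $G$ and under shifts. For $f\in\Omega^*$, let $v_i(f)$ be the hinge that governs $(i,+)$, and let
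\[
\Pi(f)=F\cap W_1\cap\dots\cap W_r\ \sim\ f(\{0\}^r\times\Z^k).
\]
Shifting $f$ changes neither $v_i(f)$ nor $\Pi(f)$.

\begin{lem}\label{lem:corner}
Let $f\in\Omega^*$, and write $\Pi=\Pi(f)$ and $v_i=v_i(f)$. Then
\[
\Pi*v_1*\dots*v_r\sim f(\N^r\times\Z^k)\quad\text{and}\quad \Pi*v_i\sim f(\N e_i+\{0\}^r\times\Z^k).
\]
Moreover, $\Pi(f)$ takes only countably many values as $f$ ranges over $\Omega^*$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:basic}(1), the maximal simplices of the canonical set $F\cap F_1^+\cap\dots\cap F_r^+$ are top simplices. Each contains every $v_i$, because $F_i^+=v_i*W_i$. A simplex of this set lies in $W_i$ exactly when it omits $v_i$. Both formulas follow.

A rich hinge of $\Pi$ governs some half-axis $(j,\epsilon)$. It does not lie in $W_j$, so $j>r$, and $(j,\epsilon)$ is tame. By (G3), the hinge belongs to a member of a fixed countable family of quasiflats. Hence all the finite complexes $\Pi(f)$ have their vertices in a fixed countable set.
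\end{proof}

\subsection{An action on hinges}
Fix a value $\Pi$ of $\Pi(f)$, and let
\[
G_\Pi=\{h\in G:h\Pi\sim\Pi\},\qquad \mathcal V_i=\{v_i(f):f\in\Omega^*,\ \Pi(f)=\Pi\}.
\]
If $h\in G_\Pi$ and $u=v_i(f)$ with $\Pi(f)=\Pi$, then $h(\Pi*u)\sim\Pi*v_i(hf)$ by Lemma~\ref{lem:corner}. So there is an action of $G_\Pi$ on $\mathcal V_i$, determined by
\[
h(\Pi*u)\sim\Pi*hu.
\]
This action need not take hinges with the same domain to hinges with the same domain, but it does respect orthogonality. Call $(u_1,\dots,u_r)\in\prod_i\mathcal V_i$ \emph{compatible} if its entries are pairwise adjacent.

\begin{lem}\label{lem:action}
Let $(u_1,\dots,u_r)$ be compatible and let $h\in G_\Pi$. Then $(hu_1,\dots,hu_r)$ is compatible, and
\[
h(\Pi*u_1*\dots*u_r)\sim\Pi*hu_1*\dots*hu_r.
\]
\end{lem}

\begin{proof}
Let $\Gamma=\Pi*u_1*\dots*u_r$. Choose $u_i'\neq u_i$ with the same domain as $u_i$, and let $E=\Pi*\{u_1,u_1'\}*\dots*\{u_r,u_r'\}$. Since $\Cone(\Pi)$ is quasi-isometric to $\R^k$, the complex $E$ is a quasiflat. A second choice of all the $u'_i$ exhibits $\Gamma$ as the intersection of two quasiflats. So $h\Gamma$ is canonical, and its maximal simplices are top simplices.

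Suppose that a top simplex $\sigma$ of $h\Gamma$ omits $hu_i$. The quasiflat $hE$ contains $\Pi*hu_i$. Flip $hu_i$ in $hE$, obtaining a quasiflat $E'$ with $\sigma\subseteq E'$ and $E'\cap(\Pi*hu_i)=\Pi$. Applying $h^{-1}$ gives $h^{-1}E'\cap(\Pi*u_i)=\Pi$, so $u_i\notin h^{-1}E'$. But $h^{-1}E'\cap\Gamma$ has full dimension, and every top simplex of $\Gamma$ contains $u_i$. This is a contradiction.

So every top simplex of $h\Gamma$ contains every $hu_i$, which proves compatibility. Each simplex of $\Pi$ lies in $h\Gamma$, and hence in one of these top simplices. Therefore $h\Gamma\supseteq\Pi*hu_1*\dots*hu_r$. The same argument applied to $h^{-1}$ gives the reverse inclusion.
\end{proof}

\subsection{Return elements}

\begin{prop}\label{prop:returns}
There are $f\in\Omega^*\cap\Omega_0$ and a finitely generated subgroup $H\leq G_\Pi$, where $\Pi=\Pi(f)$, such that the following hold with $v_i=v_i(f)$.
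\begin{enumerate}
\item $F\prec H$.
\item For $i\neq j$, every hinge in $Hv_i$ is adjacent to every hinge in $Hv_j$.
\item For each $i\leq r$ and each $N$, the set $\{h^{-1}v_i: h\in H\cap f([N,\infty)^\nu)\}$ is infinite.
\end{enumerate}
\end{prop}

\begin{proof}
The function assigning to $f\in\Omega^*$ the complex $\Pi(f)$ and the domains of the $v_i(f)$ takes countably many values. It is Borel, by (G1) and because a bound on the Hausdorff distance from $f(\{0\}^r\times\Z^k)$ to a given set is a closed condition. By Baire's theorem, there are a nonempty open $O\subseteq\Omega_0$ and a set $O^*\subseteq O\cap\Omega^*$, comeagre in $O$, on which it takes a constant value $(\Pi,U_1,\dots,U_r)$.

By (G1), each $v_i$ is a Borel map from $O^*$ to the separable metrisable space $\partial\C U_i$. After removing a meagre set from $O^*$, these maps are continuous \cite[Thm.~8.38]{Kec}. Since $\Z^\nu$ is countable, we can choose $f\in O^*$ such that $n\cdot f\in O^*$ whenever $n\cdot f\in O$. Let $R$ be the set of such $n$. It contains $0$ and is coarsely dense in $\Z^\nu$.

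For $u\in\mathcal V_i$, let $\Lk(u)$ be the set of tuples $(u_j)_{j\neq i}$ that form a compatible tuple together with $u$. This set depends only on the domain of $u$. By Lemma~\ref{lem:action}, $\Lk(hu)=h\Lk(u)$ for $h\in G_\Pi$. Let $H_1\leq G_\Pi$ be the subgroup preserving each of $\Lk(v_1),\dots,\Lk(v_r)$.

Let $n\in R$ and $h=f(n)$. Since $\Pi(n\cdot f)=\Pi$, we have $h\in G_\Pi$. The hinge $h^{-1}v_i=v_i(n\cdot f)$ has domain $U_i$, so it has the same link as $v_i$. Thus $f(R)\subseteq H_1$. The set $f(R)$ is coarsely connected and contains $1$. So it lies in the subgroup $H$ generated by the elements of $H_1$ of length at most some constant. This gives (1).

Let $h_1,\dots,h_r\in H$. Since $\Lk(h_iv_i)=\Lk(v_i)$, we may replace $v_i$ by $h_iv_i$ in the compatible tuple $(v_1,\dots,v_r)$, one coordinate at a time, without losing compatibility. This gives (2).

By minimality, the points $n\cdot f$ with $n\in R\cap[N,\infty)^\nu$ are dense in $O$. If (3) failed for $i$, then by continuity $v_i$ would take only finitely many values on $O^*$. Each of the finitely many complexes $\Pi*v_i(f')$, with $f'\in O^*$, lies in a quasiflat and coarsely contains the half-axis $(i,+)$ of $f'$. So $\Omega(i,+,\mathcal Q)$ would contain the non-meagre set $O^*$ for some finite $\mathcal Q$. This contradicts Lemma~\ref{lem:wild}.
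\end{proof}

\section{An invariant product}\label{sec:product}

We keep $f$, $H$, $\Pi$ and $v_i$ from Proposition~\ref{prop:returns}. We use the classification of actions on hyperbolic spaces \cite[\S3]{CCMT}. The limit set is empty exactly when orbits are bounded. If it has more than two points, then it is infinite and the group contains a free subsemigroup of rank two. In that case the action either is \emph{focal}, with exactly one fixed boundary point, or is of \emph{general type}, with two independent loxodromic elements and no finite orbit in the boundary.

\begin{thm}\label{thm:product}
There are an $H$--invariant set $P$ with $H\subseteq P\subseteq G$, countable hyperbolic graphs $Y_1,\dots,Y_r$ with isometric $H$--actions, and a quasi-isometry
\[
(p_0,p_1,\dots,p_r)\colon P\to\R^k\times Y_1\times\dots\times Y_r
\]
with the following properties. Write $o_i=p_i(1)$.
\begin{enumerate}
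\item For $i\geq1$, the distance from $p_i(hx)$ to $hp_i(x)$ is bounded over $h\in H$ and $x\in P$.
\item There are geodesic rays $\beta_i\subseteq Y_i$ starting at $o_i$ such that $\R^k\times\prod_i\beta_i\prec H$.
\item The action of $H$ on each $Y_i$ is of general type.
\end{enumerate}
\end{thm}

Here and below, subsets of the product are regarded as subsets of $P$ by means of a fixed quasi-inverse.

\begin{proof}
If $r=0$, then $\Pi\sim F$, and Lemma~\ref{lem:morse} shows that we may take $P=HF$. So let $r\geq1$, and put $\mathcal A_i=Hv_i$. These are infinite sets, by Proposition~\ref{prop:returns}(3).

Apply Lemma~\ref{lem:products} to the sets of domains of $\Pi,\mathcal A_1,\dots,\mathcal A_r$, omitting $\Pi$ if $k=0$. This is possible by Proposition~\ref{prop:returns}(2), and because $\nu\geq2$. We obtain a quasi-isometrically embedded product $X_0\times\dots\times X_r$ in $G$, where $X_0$ is a point if $k=0$. Choose $Z_0\subseteq X_0$ with $Z_0\sim\Pi$. It is quasi-isometric to $\R^k$.

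For $i\geq1$, the domains in $\mathfrak S_i$ are orthogonal to $\nu-1$ pairwise orthogonal unbounded domains. So $X_i$ is an HHS of rank one, and it is hyperbolic by (H2). We replace it by a quasi-isometric locally finite graph. The rays $\gamma_u$ identify $\mathcal A_i$ with a subset of $\partial X_i$. Let $Z_i\subseteq X_i$ be the union of all geodesics joining distinct points of $\mathcal A_i$. It is quasiconvex.

Let $T_i$ be the set of triples of distinct points of $\mathcal A_i$. Let $c(t)\in Z_i$ be a centre of the ideal triangle $t\in T_i$. For $\mathbf t=(t_1,\dots,t_r)\in\prod_iT_i$, put
\[
\Phi(\mathbf t)=Z_0\times\{(c(t_1),\dots,c(t_r))\}.
\]

\setcounter{claim}{0}
\begin{claim}\label{claim:fibres}
The Hausdorff distance between $h\Phi(\mathbf t)$ and $\Phi(h\mathbf t)$ is bounded over all $h\in H$ and all $\mathbf t$. The group $H$ acts on $T_i$ by uniform quasi-isometries of the pseudometric $d(c(t),c(t'))$.
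\end{claim}

\begin{proofofclaim}
For $u_i\neq u_i'$ in $\mathcal A_i$, let $(u_i,u_i')$ be a geodesic joining them. Then $Z_0\times\prod_i(u_i,u_i')$ is a quasiflat with uniform constants, and its complex is $\Pi*\{u_1,u_1'\}*\dots*\{u_r,u_r'\}$. By Lemma~\ref{lem:action}, its image under $h$ is at finite Hausdorff distance from $Z_0\times\prod_i(hu_i,hu_i')$. By Lemma~\ref{lem:morse}, that distance is uniformly bounded.

Up to uniformly bounded Hausdorff distance, $\Phi(\mathbf t)$ is the set of points uniformly close to all $3^r$ quasiflats obtained by choosing one side of each triangle $t_i$. This gives the first assertion.

The Hausdorff distance between $\Phi(\mathbf t)$ and $\Phi(\mathbf t')$ is comparable to $\sum_id(c(t_i),c(t_i'))$. Take $\mathbf t$ and $\mathbf t'$ differing in one coordinate to get the second assertion.
\end{proofofclaim}

\begin{claim}\label{claim:dense}
The set $c(T_i)$ is coarsely dense in $Z_i$.
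\end{claim}

\begin{proofofclaim}
Fix $\mathbf t$. By Claim~\ref{claim:fibres} and finite generation, $c(Ht_i)$ is coarsely connected, and each $h\in H$ is uniformly close to $\Phi(h\mathbf t)$. Since $\Pi*v_i\prec F\prec H$, we have $\Pi*u\prec H$ for every $u\in\mathcal A_i$. Hence $c(Ht_i)$ accumulates at every point of $\mathcal A_i$.

Let $y$ lie on a geodesic $(u,u')$ with $u,u'\in\mathcal A_i$. Closest-point projection to $(u,u')$ is coarsely lipschitz, so some $c(ht_i)$ projects uniformly close to $y$. The projection of the centre of a triple is coarsely the middle one of the projections of its three points. So some $w\in\mathcal A_i-\{u,u'\}$ projects uniformly close to $y$. Then $c(u,u',w)$ is uniformly close to $y$.
\end{proofofclaim}

Fix a large constant $s$. Let $Y_i$ be the graph with vertex set $T_i$ in which $ht$ and $ht'$ are joined whenever $h\in H$ and $d(c(t),c(t'))\leq s$. The group $H$ acts on $Y_i$ by isometries. By the two claims, $c\colon Y_i\to Z_i$ is a quasi-isometry, and all $H$--translates of $Z_0\times\dots\times Z_r$ lie in a fixed neighbourhood of that set. Let $P$ be the union of $H$ and these translates.

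Claim~\ref{claim:fibres} now gives (1). The induced action on $\partial Y_i$ extends the action on $\mathcal A_i$. Let $\beta_i$ be a ray from $o_i$ to $v_i$. Then (2) holds, because $\R^k\times\prod_i\beta_i\sim\Pi*v_1*\dots*v_r\prec F\prec H$.

It remains to prove (3), say for $Y_1$. The limit set contains the infinite set $Hv_1$, so we need only exclude a fixed point $\xi\in\partial Y_1$. Suppose there is one. Note that $\xi\neq v_1$. In what follows, the word ``uniformly'' means independently of the element $h$.

Take $N$ large, and let $h\in H\cap f([N,\infty)^\nu)$. Then $h$ is uniformly close to $\R^k\times\prod_i\beta_i$, and $ho_1$ is far along $\beta_1$. So $ho_1$ is uniformly close to a geodesic $(\xi,v_1)$, and hence $o_1$ is uniformly close to a geodesic $(\xi,h^{-1}v_1)$. Let $\beta^h$ be the subray of the latter that runs from near $o_1$ to $h^{-1}v_1$, and put
\[
D_h=\R^k\times\beta^h\times\{(o_2,\dots,o_r)\}.
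\]
The set $hD_h$ lies in a uniform neighbourhood of $\R^k\times\prod_i\beta_i$. By (2), $D_h$ lies in a uniform neighbourhood of $H$.

Let $S$ be the set of elements of $H$ that are within this uniform distance of some $D_h$. For large $n$, each $D_h$ accounts for at least $\eta n^{k+1}$ elements of $S$ of length at most $n$, where $\eta>0$ is uniform. If $h^{-1}v_1\neq h'^{-1}v_1$, then $\beta^h$ and $\beta^{h'}$ diverge, so $D_h$ and $D_{h'}$ share only $O(n^k)$ of these elements. By Proposition~\ref{prop:returns}(3), it follows that
\[
\frac{\#\{g\in S:|g|\leq n\}}{n^{k+1}}\longrightarrow\infty.
\]

On the other hand, if $g\in S$, then a ray from $go_1$ to $\xi$ passes uniformly close to $o_1$. Since $g$ fixes $\xi$, the point $g^{-1}o_1$ is uniformly close to a fixed ray $[o_1,\xi)$. For $j\geq2$, the point $g^{-1}o_j$ is uniformly close to $o_j$. So $S^{-1}\prec\R^k\times[o_1,\xi)\times\{(o_2,\dots,o_r)\}$, and $S^{-1}$ has only $O(n^{k+1})$ elements of length at most $n$. Inversion preserves length, so this is a contradiction.
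\end{proof}

\section{Closing a quasiflat}\label{sec:closing}

We keep the notation of Theorem~\ref{thm:product}. A \emph{fibre} is a set $\R^k\times\{y\}$ with $y\in\prod_iY_i$. Let $\Phi$ be the fibre over $(o_1,\dots,o_r)$. We write $\|g\|=\lim_n|g^n|/n$ for stable length, which is invariant under conjugation. On an undistorted free abelian subgroup $A$, it extends to a norm on $A\otimes\R$. We also use that a finitely generated group quasi-isometric to $\R^n$ is virtually $\Z^n$ \cite{Gro,Pan}.

\subsection{The Euclidean factor}
For $s\geq0$, let
\[
\Lambda_s=\{h\in H: d(o_i,ho_i)\leq s\text{ for all }i\geq1\}.
\]
This set is symmetric, and $\Lambda_s\Lambda_s\subseteq\Lambda_{2s}$. By Theorem~\ref{thm:product}, we have $\Lambda_s\sim\Phi$ for all large $s$.

\begin{lem}\label{lem:A}
There is an undistorted subgroup $A\cong\Z^k$ of $H$ that is commensurated by $H$ and satisfies $A\sim\Phi$. It has bounded orbits in each $Y_i$.
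\end{lem}

\begin{proof}
Fix a large $s$, and let $S_n=\{h\in\Lambda_s:|h|\leq n\}$. Both $S_n$ and $S_nS_n$ have cardinality comparable to $n^k$, so the ratio $\#(S_nS_n)/\#S_n$ is bounded. By \cite[Cor.~1.7]{BGT}, a finite set with bounded ratio is covered by boundedly many cosets of a finitely generated virtually nilpotent subgroup. Thus $S_n$ is covered by $m$ right cosets of such a subgroup $N_n\leq H$, with $m$ independent of $n$.

Fix a non-principal ultrafilter, and let $N_\infty$ be the group of elements that lie in almost every $N_n$. Among any $m+1$ elements of $\Lambda_s$, two lie in the same right coset of $N_\infty$. So $\Phi\prec N_\infty$. Since $\Phi$ is coarsely connected, $\Phi\prec N_0$, where $N_0$ is generated by the elements of $N_\infty$ of length at most some constant. The group $N_0$ is finitely generated, so it lies in some $N_n$ and is virtually nilpotent.

Among the finitely generated virtually nilpotent subgroups $A\leq H$ with $\Phi\prec A$, choose one of least Hirsch length. For $h\in H$ we have $\Phi\sim h\Phi\prec hA\sim hAh^{-1}$. The coarse intersection of two subgroups is their intersection, so $\Phi\prec A\cap hAh^{-1}$. By the choice of $A$, this intersection has finite index in both $A$ and $hAh^{-1}$. Thus $H$ commensurates $A$.

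The limit set of $A$ in $\partial Y_i$ is therefore $H$--invariant. It has at most two points, since $A$ contains no free subsemigroup of rank two. As the action of $H$ is of general type, this limit set is empty, and $A$ has bounded orbits. So $A\prec\Phi$, and hence $A\sim\Phi$. It follows that $A$ is undistorted and quasi-isometric to $\R^k$. Pass to a finite-index subgroup isomorphic to $\Z^k$.
\end{proof}

If $r=0$, this proves Theorem~\ref{thm:main}. Assume from now on that $r\geq1$.

\subsection{A regular element}

\begin{lem}\label{lem:regular}
Some $g\in H$ is loxodromic on every $Y_i$ and centralises a finite-index subgroup of $A$.
\end{lem}

\begin{proof}
Conjugation defines a homomorphism $\mu\colon H\to GL(A\otimes\mathbb Q)$, whose image preserves the norm $\|\cdot\|$. Let $K$ be its kernel. It contains $A$, and each of its elements centralises a finite-index subgroup of $A$.

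We claim that $K$ has unbounded orbits in each $Y_i$. Suppose that it has bounded orbits in $Y_1$, say. By Theorem~\ref{thm:product}(2), there are $h_n\in H$ such that $d(o_1,h_no_1)\to\infty$, while $d(o_j,h_no_j)$ is bounded for $j\geq2$. The groups $h_n^{-1}Ah_n$ move $o_1$ a uniformly bounded distance, since they lie in $K$. They move each $o_j$ with $j\geq2$ a uniformly bounded distance, since $A$ has bounded orbits in $Y_j$.

So these groups all lie in one set $\Lambda_s$, which is covered by finitely many right cosets of $A$. Hence there is $m\geq1$ such that $\mu(h_n^{-1})$ maps $mA$ into $A$ for all $n$. Only finitely many isometries of $A\otimes\R$ do this. After passing to a subsequence, $\mu(h_n)$ is constant. Then the elements $h_nh_1^{-1}$ lie in $K$ and move $h_1o_1$ unboundedly far. This contradiction proves the claim.

The limit set of $K$ in $\partial Y_i$ is nonempty and $H$--invariant, so it is infinite. The action of $K$ is not focal, since its unique fixed point would be fixed by $H$. So $K$ is of general type on every $Y_i$.

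Choose a finite symmetric subset of $K$ that contains two independent loxodromic elements for each $Y_i$. By \cite[Thm.~1.4]{MT}, the $n$th step of the corresponding simple random walk is loxodromic on $Y_i$ with probability tending to $1$. So some $g\in K$ is loxodromic on all of the $Y_i$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Replace $A$ by a finite-index subgroup that commutes with $g$, and let $B=\langle A,g\rangle\cong\Z^{k+1}$. Stable length is a seminorm on $B\otimes\R$. It is a norm on $A\otimes\R$, and it is bounded below by a multiple of the absolute value of the $g$--coordinate, since $g$ is loxodromic and $A$ has bounded orbits. So it is a norm.

Let $\ell_i$ be a quasi-axis of $g$ in $Y_i$, and consider the quasiflat
\[
E=\R^k\times\ell_1\times\dots\times\ell_r.
\]
Since $A$ commutes with $g$ and has bounded orbits, it moves the points of $\ell_i$ a uniformly bounded distance. In particular, the sets $bE$, for $b\in B$, are at uniformly bounded Hausdorff distance from $E$. We will show that the centraliser $C_G(B)$ satisfies $C_G(B)\sim E$. It is then finitely generated, undistorted and quasi-isometric to $\R^\nu$. So it is virtually $\Z^\nu$, and the theorem follows.

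\setcounter{claim}{0}
\begin{claim}
$E\prec C_G(B)$.
\end{claim}

\begin{proofofclaim}
Fix a basis $b_0,\dots,b_k$ of $B$, and let $x\in E$. All constants below are independent of $x$.

Let $M_x$ be the union of the $B$--translates of the $s$--neighbourhood in $G$ of the fibre through $x$. Each $b_j$ moves this fibre a uniformly bounded Hausdorff distance. So, for a suitable constant $s$, the set $M_x$ spans a connected subgraph of the Cayley graph. It lies in a uniform neighbourhood of the union of the fibres through the points $g^nx$, with $n\in\Z$. Hence it has at most $Cn^{k+1}$ points in the ball of radius $n\geq1$ about $x$.

For any $z\in G$ and $b\in B$ we have $d(x,bz)\leq|x|+|b|+|z|$. So, once $n$ is large enough, the orbit $Bz$ has at least $\eta n^{k+1}$ points in that ball, where $\eta>0$ depends only on $B$. Therefore $M_x$ consists of at most $C/\eta$ orbits.

Since $M_x$ is connected, $B$ is generated by elements $b$ with $d(x,bx)\leq 2C/\eta$. These satisfy $\|b\|\leq 2C/\eta$, so they lie in a finite subset of $B$ that does not depend on $x$. A finite set has finitely many subsets, so each $b_j$ is a word of uniformly bounded length in these generators. Hence $d(x,b_jx)$ is uniformly bounded.

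Thus the tuple $(x^{-1}b_jx)_j$ takes finitely many values as $x$ ranges over $E$. If $x$ and $x'$ give the same tuple, then $x'\in C_G(B)x$. So $E$ lies in finitely many right cosets of $C_G(B)$.
\end{proofofclaim}

\begin{claim}
$C_G(B)\prec E$.
\end{claim}

\begin{proofofclaim}
Regard $\ell_i$ as a line in the rank one HHS $X_i$ from the proof of Theorem~\ref{thm:product}. By Theorem~\ref{thm:BHS}, its two ends are given by hinges $a_i^\pm$, where $a_i^+$ is the attracting end of $g$. So the complex of $E$ is $\Pi*\{a_1^+,a_1^-\}*\dots*\{a_r^+,a_r^-\}$. Let $\tau$ be a maximal simplex of $\Pi$, empty if $k=0$, and let $\sigma=\tau*a_1^+*\dots*a_r^+$.

The coset $g^nA$ is uniformly close to the whole fibre through $g^n$. So we can choose $z_n\in g^nA$ within bounded distance of points of the orthant $O_\sigma$ all of whose coordinates tend to infinity.

Let $c\in C_G(B)$. Since $cz_n=z_nc$, the points $z_n$ lie within bounded distance of the quasiflat $cE$. Apply Lemma~\ref{lem:cone} to the complex $E\cup cE$. Since $\sigma$ is a maximal simplex, larger and larger balls in its cone about these points lie inside the orthant of $\sigma$. Hence there are $D$ and $R_n\to\infty$ such that each point of $cE$ within distance $R_n$ of $z_n$ is within distance $D$ of $E$.

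Now apply $z_n^{-1}$. It commutes with $c$, so it preserves both $E$ and $cE$ up to uniformly bounded Hausdorff distance. Letting $n\to\infty$ gives $cE\prec E$. A quasi-isometric embedding $\R^\nu\to\R^\nu$ is coarsely surjective, so $cE\sim E$. By Lemma~\ref{lem:morse}, the Hausdorff distance between $cE$ and $E$ is bounded independently of $c$. Hence so is $d(c,E)$.
\end{proofofclaim}

The two claims give $C_G(B)\sim E$, which completes the proof of Theorem~\ref{thm:main}. \qed

\section{Applications}\label{sec:applications}

\begin{proof}[Proof of Corollary~\ref{cor:hyp}]
Hyperbolic groups have no $\Z^2$ subgroups. If $G$ is not hyperbolic, then (H2) shows that the integer $\nu$ of Proposition~\ref{prop:omega} is at least $2$. Apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:qi}]
By the coarse flat torus theorem of \cite{AH}, a $\Z^n$ subgroup of an HHG preserves a quasi-isometrically embedded copy of $\R^n$. So $\R^n$ embeds quasi-isometrically in any group $G$ quasi-isometric to $\Gamma$, and such a group is quasi-isometric to an HHS. Theorem~\ref{thm:main} gives an undistorted $\Z^\nu\leq G$ with $\nu\geq n$.
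\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cat0}]
The group $G$ is finitely generated and quasi-isometric to $X$, so it contains $\Z^n$ by Theorem~\ref{thm:main}. Apply the Flat Torus Theorem \cite[Thm.~II.7.1]{BH}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:martelli}]
The group is finitely generated, is not hyperbolic and has no $\Z^2$ subgroup \cite{Mar}. Apply Corollary~\ref{cor:hyp}.
\end{proof}

\appendix
\section{Limits of HHS structures}\label{app:limits}

We use two standard simplifications of the axioms. First, by \cite[Prop.~1.11]{BHS19}, the downward maps $\rho$ may be omitted if bounded geodesic image is stated as follows: whenever $U\propnest V$ and $d_U(x,y)$ is large, every geodesic from $\pi_V(x)$ to $\pi_V(y)$ passes near $\rho^U_V$. Second, by a theorem of Berlyne and Russell \cite[Thm.~A.1]{ABD}, the existence of containers may be replaced by a bound on the size of pairwise orthogonal sets. Such a structure becomes an HHS structure after adding domains whose hyperbolic spaces are points.

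\begin{lem}\label{lem:limit}
Let $\mathfrak S_n$ be HHS structures on $G$ with the same parameters, and let $\omega$ be a non-principal ultrafilter. Then there are an HHS structure $\mathfrak S_\omega$ on $G$ and a constant $\kappa$ with the following properties.
\begin{enumerate}
\item Apart from domains whose hyperbolic spaces are points, each $U\in\mathfrak S_\omega$ is an $\omega$--class of sequences $U_n\in\mathfrak S_n$. The quantities $d_U(x,y)$ and $\lim_\omega d_{U_n}(x,y)$ differ by at most $\kappa$. Two such domains are orthogonal exactly when $\omega$--almost all their terms are.
\item If $\lim_\omega d_{U_n}(x,y)\geq\kappa$ for some $x,y\in G$, then $(U_n)$ represents a domain of $\mathfrak S_\omega$.
\end{enumerate}
\end{lem}

\begin{proof}
For $U\in\mathfrak S_n$, let $\delta(U)$ be the supremum of $d_V(1,\rho^U_V)$ over all $V$ with $U\propnest V$ or $U\pitchfork V$, taken to be $0$ if there is no such $V$. Call a sequence $(U_n)$ \emph{visible} if $\lim_\omega\delta(U_n)<\infty$. Take as domains the $\omega$--classes of visible sequences, with nesting and orthogonality decided by $\omega$. Let $\C U$ be the unscaled ultralimit of the spaces $\C U_n$, based at $\pi_{U_n}(1)$. Define $\pi_U$ and $\rho^U_V$ as ultralimits. Visibility ensures that $\rho^U_V$ is nonempty. The sequence of maximal domains is visible.

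Suppose that $d_{U_n}(x,y)$ exceeds a large uniform constant $\kappa$. By consistency and bounded geodesic image, each $\rho^{U_n}_V$ lies near a geodesic from $\pi_V(x)$ to $\pi_V(y)$. So $\delta(U_n)$ is bounded in terms of $|x|$ and $|y|$. This proves (2), and it gives the uniqueness axiom.

Hyperbolicity, the coarse lipschitz property, consistency, bounded geodesic image, and the bounds on chains and on pairwise orthogonal sets all pass directly to the limit. Hierarchy paths between two given points lie in a finite subset of $G$, so the images of the $\pi_U$ are uniformly quasiconvex. Two axioms remain.

\smallskip
\noindent\textbf{Partial realisation.} Let $V^1,\dots,V^m$ be pairwise orthogonal visible domains, and let $y_1,\dots,y_m\in G$. The construction of product regions in $\mathfrak S_n$ gives a point $x_n$ whose projection to a domain $V$ is uniformly close to
\begin{itemize}
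\item $\pi_V(y_j)$, if $V\nest V^j_n$;
\item $\rho^{V^j_n}_V$, if $V^j_n\propnest V$ or $V^j_n\pitchfork V$;
\item $\pi_V(1)$, if $V$ is orthogonal to every $V^j_n$.
\end{itemize}
By visibility, $\sup_Vd_V(1,x_n)$ is bounded for $\omega$--almost all $n$. By uniqueness and local finiteness, $x_n$ is constant for $\omega$--almost all $n$. This constant is the required point.

\smallskip
\noindent\textbf{Large links.} Fix a visible domain $V$ and points $x,y\in G$. In $\mathfrak S_n$, consider the $\nest$--maximal members of $\{T\propnest V_n:d_T(x,y)\geq\kappa\}$. Each is nested in one of the domains supplied by the large links axiom, and the number of those is linearly bounded in $d_{V_n}(x,y)$. By the passing-up lemma \cite[Lem.~2.5]{BHS19} and maximality, each supplied domain contains only boundedly many of them. So their number is also linearly bounded in $d_{V_n}(x,y)$. They form visible sequences by (2), and their sets $\rho^T_{V_n}$ lie near a geodesic from $\pi_{V_n}(x)$ to $\pi_{V_n}(y)$. Their limits verify the axiom.

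\smallskip
Finally, add containers by \cite[Thm.~A.1]{ABD}, and replace each $\C U$ by a uniform neighbourhood of $\pi_U(G)$. This changes the distances $d_U$ by a uniformly bounded amount.
\end{proof}

\begin{thebibliography}{BKMM12}

\bibitem[ABD21]{ABD} C.~Abbott, J.~Behrstock and M.~Durham, \emph{Largest acylindrical actions and stability in hierarchically hyperbolic groups}, with an appendix by D.~Berlyne and J.~Russell, Trans. Amer. Math. Soc. Ser.~B 8 (2021).

\bibitem[AH26]{AH} P.~Azuelos and M.~Hagen, \emph{Periodic quasiflats in hierarchically hyperbolic spaces}, arXiv:2608.01513.

\bibitem[BS91]{BS} V.~Bangert and V.~Schroeder, \emph{Existence of flat tori in analytic manifolds of nonpositive curvature}, Ann. Sci. \'Ecole Norm. Sup. 24 (1991).

\bibitem[BHS17]{BHS17} J.~Behrstock, M.~Hagen and A.~Sisto, \emph{Hierarchically hyperbolic spaces I: curve complexes for cubical groups}, Geom. Topol. 21 (2017).

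\bibitem[BHS19]{BHS19} J.~Behrstock, M.~Hagen and A.~Sisto, \emph{Hierarchically hyperbolic spaces II: combination theorems and the distance formula}, Pacific J. Math. 299 (2019).

\bibitem[BHS21]{BHS21} J.~Behrstock, M.~Hagen and A.~Sisto, \emph{Quasiflats in hierarchically hyperbolic spaces}, Duke Math. J. 170 (2021).

\bibitem[BKMM12]{BKMM} J.~Behrstock, B.~Kleiner, Y.~Minsky and L.~Mosher, \emph{Geometry and rigidity of mapping class groups}, Geom. Topol. 16 (2012).

\bibitem[Bow16]{Bow} B.~Bowditch, \emph{Some properties of median metric spaces}, Groups Geom. Dyn. 10 (2016).

\bibitem[BGT12]{BGT} E.~Breuillard, B.~Green and T.~Tao, \emph{The structure of approximate groups}, Publ. Math. IH\'ES 116 (2012).

\bibitem[BH99]{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[CCMT15]{CCMT} P.-E.~Caprace, Y.~Cornulier, N.~Monod and R.~Tessera, \emph{Amenable hyperbolic groups}, J. Eur. Math. Soc. 17 (2015).

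\bibitem[CZ13]{CZ} P.-E.~Caprace and G.~Zadnik, \emph{Regular elements in CAT(0) groups}, Groups Geom. Dyn. 7 (2013).

\bibitem[CCT26]{CCT} C.~Cashen, M.~Chu and J.~Tao, \emph{Hierarchical hyperbolicity of Coxeter groups}, arXiv:2611.17426.

\bibitem[DHS17]{DHS} M.~Durham, M.~Hagen and A.~Sisto, \emph{Boundaries and automorphisms of hierarchically hyperbolic spaces}, Geom. Topol. 21 (2017).

\bibitem[Gro81]{Gro} M.~Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES 53 (1981).

\bibitem[HMS24]{HMS} M.~Hagen, A.~Martin and A.~Sisto, \emph{Extra-large type Artin groups are hierarchically hyperbolic}, Math. Ann. 388 (2024).

\bibitem[HK18]{HK} J.~Huang and B.~Kleiner, \emph{Groups quasi-isometric to right-angled Artin groups}, Duke Math. J. 167 (2018).

\bibitem[Kec95]{Kec} A.~Kechris, \emph{Classical descriptive set theory}, Springer, 1995.

\bibitem[Kle99]{Kle} B.~Kleiner, \emph{The local structure of length spaces with curvature bounded above}, Math. Z. 231 (1999).

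\bibitem[KL97]{KL} B.~Kleiner and B.~Leeb, \emph{Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES 86 (1997).

\bibitem[LM21]{LM} I.~Leary and A.~Minasyan, \emph{Commensurating HNN extensions: nonpositive curvature and biautomaticity}, Geom. Topol. 25 (2021).

\bibitem[MT18]{MT} J.~Maher and G.~Tiozzo, \emph{Random walks on weakly hyperbolic groups}, J. Reine Angew. Math. 742 (2018).

\bibitem[Mar22]{Mrg} A.~Margolis, \emph{Discretisable quasi-actions I: topological completions and hyperbolicity}, preprint, 2022.

\bibitem[Mar25]{Mar} B.~Martelli, \emph{A 4-dimensional pseudo-Anosov homeomorphism}, preprint, 2025.

\bibitem[Pan83]{Pan} P.~Pansu, \emph{Croissance des boules et des g\'eod\'esiques ferm\'ees dans les nilvari\'et\'es}, Ergodic Theory Dynam. Systems 3 (1983).

\bibitem[PS23]{PS} H.~Petyt and D.~Spriano, \emph{Unbounded domains in hierarchically hyperbolic groups}, Groups Geom. Dyn. 17 (2023).

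\end{thebibliography}

\end{document}
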